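\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\m{\mathfrak m}
\newcommand\OO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cW{\mathcal W}
\newcommand\sT{\mathsf T}
\newcommand\sD{\mathsf D}
\newcommand\Jh{\widehat J}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ord{ord}

\begin{document}
\title[A $p$-adic Lusztig--Shoji algorithm]{A $p$-adic Lusztig--Shoji algorithm and explicit character expansions}
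\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50, 22E35}
\keywords{$p$-adic group, local character expansion, nilpotent orbital integral, Shalika germ, Green function}

\begin{abstract}
We determine all coefficients of the local character expansions of all depth-$0$ representations of a reductive $p$-adic group, for large $p$, in terms of characters of finite groups. With Spice's reduction to depth $0$, this makes explicit the asymptotic expansions of tame supercuspidal characters, singular ones included. The main result computes the nilpotent orbital integrals of all depth-$0$ Moy--Prasad cosets by an orthogonalisation, for a degenerating inner product that is Macdonald's in type $\mathsf A$. It also yields the Shalika germs of all unramified elements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Near a semisimple element, a character of a reductive $p$-adic group $G$ is a finite combination of Fourier transforms of orbital integrals. This has been known since the work of Howe \cite{Ho} and Harish-Chandra \cite{HC}, but their theorem gives no formula for the coefficients. Building on work of Kim and Murnaghan \cite{KM}, Spice \cite{Sp1,Sp2} has shown how to obtain an expansion for any of Yu's tame supercuspidal representations from an expansion for a depth-$0$ representation of a smaller group. The depth-$0$ expansion must be supplied. For representations induced from Deligne--Lusztig representations, one can use semisimple orbits \cite{DR}. The expansion that is always available, and is canonical, is the one in terms of nilpotent orbits, and its coefficients have not been known.

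The obstacle is easy to locate. Barbasch and Moy \cite{BM} and DeBacker \cite{De1,De2} showed that these coefficients solve a triangular linear system. Its right-hand side comes from characters of finite groups. Its matrix consists of the volumes
\begin{equation}\label{eq:volumes}
\mu_\OO(e+\g_{x,0+})
\end{equation}
of the intersections of nilpotent orbits with Moy--Prasad cosets. The diagonal entries are easy, and lead to the leading coefficients, which also have an interpretation by Whittaker models \cite{MW}. The constant term is accessible by other means \cite{SS}. Any one of the remaining entries can be written as a $p$-adic integral \cite{RR}, or approached through the recursions behind the homogeneity theorems \cite{W2,De1}, but no description of the matrix has been available. Such volumes are also an unexplained input to Tsai's algorithm for Shalika germs \cite{Ts}.

For general linear groups, where every nilpotent orbit is Richardson, there is a complete theory \cite{Ho,W1,KT,Gu}, and some groups of small rank have been treated directly. In general, Waldspurger has expanded depth-$0$ characters in a different basis, built from generalised Green functions \cite{W5}. He has also determined enough of its relation to the nilpotent basis to study stability \cite{W4,W7}.

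In this paper we compute all the volumes \eqref{eq:volumes}, for every connected reductive group and all large $p$. The answer is as follows. As $x$ and $e$ vary, the volumes form a family of functions on the nilpotent cones of the finite Lie algebras $\g_{x,0}/\g_{x,0+}$, compatible with Harish-Chandra restriction. A compatible family $\phi$ has a cuspidal component $\kappa_M\phi$ for each Levi subgroup $M$, and this has a natural $\ell^2$ norm. Put
\[
\|\phi\|_\varepsilon^2=\sum_M\varepsilon^{\dim A_M/A_G}\,\|\kappa_M\phi\|^2,
\]
where $A_M$ is the split centre of $M$. Our main result, Theorem \ref{thm:main}, says:
\begin{quote}
\emph{Among the compatible families with the same leading terms as $\mu_\OO$, take the shortest one for $\|\cdot\|_\varepsilon$. Its limit as $\varepsilon\to0$ is $\mu_\OO$.}
\end{quote}
The recipe involves no $p$-adic integration. It is explicit in the same sense as the Lusztig--Shoji algorithm \cite{Sh,Lu1}, which determines Green functions from their supports, leading terms and orthogonality. For split groups and ordinary Green functions, it becomes the limit as $t\to1$ of an orthogonalisation of class functions on the affine Weyl group, with weight
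\[
\frac{\det(1-tw)}{\det(q-w)}
\]
(Theorem \ref{thm:weyl}). On the finite Weyl group, this is the Lusztig--Shoji weight at $t=0$, and it is essentially the weight of the elliptic fake degrees of Ciubotaru and Opdam \cite{CO} at $t=1$. For $\operatorname{GL}_n$ it defines Macdonald's inner product. That Macdonald theory at $t=1$ governs the Shalika germs of $\operatorname{GL}_n$ was found by Kivinen and Tsai \cite{KT}.

We deduce every coefficient of the local character expansions of every depth-$0$ representation, supercuspidal or not (Theorem \ref{thm:char}). This supplies the input to \cite{Sp2} (Corollary \ref{cor:yu}). We also obtain all Shalika germs, and all values of Fourier transforms of nilpotent orbital integrals, at unramified elements (Theorem \ref{thm:values}). Some restriction on the element is needed in this last result, since germs at ramified elements count points on curves of positive genus \cite{Ha}.

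\subsection{Structure of the paper}

We fix notation in \S\ref{sec:notation}. In \S\ref{sec:hyps} we state our hypothesis on $p$ and the results that we take from the literature. In \S\ref{sec:families} we identify nilpotent distributions with compatible families. That section is a variant of constructions of Waldspurger \cite{W4,W7}, with proofs included because we need a precise form.

The two new ingredients are in \S\ref{sec:orth}. Theorem \ref{thm:A} says that Fourier transforms of nilpotent orbits of different dimensions are orthogonal on the topologically nilpotent elliptic set. This alone determines them only modulo induced distributions. Theorem \ref{thm:B} removes the ambiguity by bounding the degrees of their other cuspidal components. It rests on the fact that weighted orbital integrals have only logarithmic singularities. We combine the two in \S\ref{sec:main}, and give the applications in \S\ref{sec:apps}.

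\section{Notation}\label{sec:notation}

\subsection{Reductive groups over local fields}

Let $k$ be a finite extension of $\mathbb Q_p$, with residue field of order $q$, uniformiser $\varpi$, and valuation normalised by $\ord(\varpi)=1$. Let $G$ be a connected reductive group over $k$, with Lie algebra $\g$. We identify groups with their rational points.

Levi subgroups are Levi components of $k$-parabolic subgroups. For such a subgroup $M$, write $A_M$ for its split centre, and put $a(M)=\dim A_M/A_G$ and $W(M)=N_G(M)/M$. A regular semisimple element of $\m$ is \emph{elliptic in $\m$} if the split part of its centraliser in $M$ is $A_M$.

For $x$ in the enlarged building $\mathcal B(G)$, we have the Moy--Prasad filtrations $G_{x,r}$ and $\g_{x,r}$. Put $\mathsf G_x=G_{x,0}/G_{x,0+}$ and $\mathsf g_x=\g_{x,0}/\g_{x,0+}$, and let $\mathsf N_x$ be the set of nilpotent elements of $\mathsf g_x$. The sets $\g_r=\bigcup_x\g_{x,r}$ are open and closed, and $\g_{0+}\cap\g_{x,0}$ is the preimage of $\mathsf N_x$. A \emph{vertex} of $G$ is a minimal facet $v$ of $\mathcal B(G)$, and $G_v$ is its stabiliser.

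Fix a character $\Lambda$ of $k$ that is trivial on the maximal ideal but not on the integers. Fix an invariant symmetric form $\langle\cdot,\cdot\rangle$ on $\g$ such that $\g_{x,r}$ and $\g_{x,(-r)+}$ are dual under $\Lambda\langle\cdot,\cdot\rangle$. These define Fourier transforms on $\g$ and on each $\mathsf g_x$, which we normalise to be unitary. Thus $\vol(\g_{x,0+})=|\mathsf g_x|^{-1/2}$, and we give $G_{x,0+}$ the same volume. The same conventions apply to the reductive subgroups that occur below, except that in quotients by $A_M$ we give the maximal pro-$p$ subgroup of $A_M$ volume $1$.

A semisimple element $Z\in\g_0$ is \emph{good} if each of its root values is $0$ or a unit. Its centraliser $H$ becomes a Levi subgroup over an unramified extension, so we regard $\mathcal B(H)$ as a subset of $\mathcal B(G)$. An element $\gamma\in G$ is \emph{absolutely semisimple} if some prime-to-$p$ power of it is central. We embed the building of its connected centraliser in $\mathcal B(G)$ as well.

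\subsection{Orbital integrals}

Let $D_G$ be the Weyl discriminant on $\g$. For a function $\theta$ on the regular semisimple set $\g^{\mathrm{rss}}$, put $\theta^\natural=|D_G|^{1/2}\theta$. For a function on a smaller Lie algebra, we use the discriminant of that algebra. For $X\in\g^{\mathrm{rss}}$ with centraliser $T$, put
\[
I_X(f)=|D_G(X)|^{1/2}\int_{T\backslash G}f(\Ad(g)^{-1}X)\,dg.
\]

For a nilpotent orbit $\OO\subseteq\g$, let $\mu_\OO$ be the invariant measure on $\OO$ that is self-dual on the tangent space at $E\in\OO$ for the pairing $\Lambda\langle E,[\cdot,\cdot]\rangle$. The \emph{degree} of $\OO$ is
\[
b(\OO)=\tfrac12(\dim G-\operatorname{rank}G-\dim\OO),
\]
where the rank is the absolute rank. Larger degree thus means a smaller orbit. Let $J=J(G)$ be the span of the $\mu_\OO$, graded by degree as $\bigoplus_bJ_b$. Let $\Jh=\bigoplus_b\Jh_b$ be the span of the $\hat\mu_\OO$. For a graded space $V$, the notations $V_{\ge b}$, $V_{>b}$ and $V_{\le b}$ have their usual meaning. A function $F$ is \emph{homogeneous of degree $b$} if $F(\varpi^2X)=q^{-2b}F(X)$.

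\subsection{Finite Lie algebras}

Let $\mathsf G$ be a connected reductive group over the residue field, and consider invariant functions on the nilpotent set of its Lie algebra. For a parabolic subalgebra $\mathsf l\oplus\mathsf u$, put
\[
\Res_{\mathsf L}\phi(Y)=|\mathsf u|^{-1}\sum_{N\in\mathsf u}\phi(Y+N).
\]
We call $\phi$ \emph{cuspidal} if all its proper restrictions vanish. Let $\sD=\sum_I(-1)^{|I|}\Ind_{\mathsf L_I}\Res_{\mathsf L_I}$ be Alvis--Curtis duality, and let $\sT\phi$ be the restriction of $\hat\phi$ to the nilpotent set.

The exponential identifies our functions with unipotently supported class functions. Hence $\Res_{\mathsf L}$ is independent of the parabolic, and $\sD$ is an involution commuting with restriction \cite{DM}. Both $\sD$ and $\sT$ are symmetric for the pairing $\sum_e\phi(e)\psi(e)$. The operator $\sT$ commutes with restriction, by a direct computation. By symmetry it commutes with induction, hence with $\sD$ and with orthogonal projection on the cuspidal functions.

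\section{Hypotheses and known results}\label{sec:hyps}

For the rest of the paper, we assume that $p>C\ord(p)$, where $C$ is a sufficiently large constant depending only on the absolute rank of $G$. Then all tori are tame, the form of \S\ref{sec:notation} exists \cite{AR}, and $\exp$ converges on $\g_{0+}$. Moreover, the following results apply to $G$ and to the subgroups that we use; compare \cite[\S5.2]{Sp2}.

\begin{fact}[\cite{HC,Ko}]\label{f:HC}
\hfill
\begin{enumerate}
\item Each $\theta\in\Jh$ is a locally integrable function, locally constant on $\g^{\mathrm{rss}}$ and invariant under translation by the centre of $\g$.
\item There are functions $\Gamma_\OO$ on $\g^{\mathrm{rss}}$, the Shalika germs, such that for each $f\in C_c^\infty(\g)$ we have $I_X(f)=\sum_\OO\Gamma_\OO(X)\mu_\OO(f)$ for all $X$ near $0$. They are invariant under translation by the centre. For $t\in k^\times$, we have $t^2\OO=\OO$ and
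\begin{equation}\label{eq:scale}
\hat\mu_\OO^\natural(tX)=|t|^{b(\OO)}\hat\mu_{t\OO}^\natural(X),\qquad
\Gamma_{t\OO}(tX)=|t|^{b(\OO)}\Gamma_\OO(X).
\end{equation}
\item For each Levi subgroup $L$, there is a map $\Ind_L\colon\Jh(L)\to\Jh(G)$ such that
\begin{equation}\label{eq:ind}
(\Ind_L\theta)^\natural(X)=\sum_{w\in L\backslash\{g\in G\,:\,gMg^{-1}\subseteq L\}}\theta^\natural(\Ad(w)X)
\end{equation}
whenever $X\in\g^{\mathrm{rss}}$ is elliptic in $\m$. The sum is finite.
\end{enumerate}
\end{fact}

In particular, $\theta\in\Jh$ lies in $\Jh_b$ if and only if $\theta^\natural$ is homogeneous of degree $b$.

\begin{fact}[{\cite{W2}, \cite[Theorem 2.1.5]{De1}}]\label{f:hom}
Let $r$ be $0$ or $0+$, and put $\mathcal D_r=\sum_xC_c(\g/\g_{x,r})$. Every invariant distribution supported in $\g_r$ agrees on $\mathcal D_r$ with an element of $J$. The Shalika germ expansion of $I_X(f)$ is valid for all $f\in\mathcal D_r$ and all regular semisimple $X\in\g_r$.
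\end{fact}

\begin{fact}[{\cite{BM}, \cite[\S\S4--5]{De2}}]\label{f:lift}
For $e\in\mathsf N_x$, an $\mathfrak{sl}_2$-triple through $e$ lifts to a triple $(E,E_0,E_-)$ in $\g_{x,0}$. The orbit $\OO(x,e)$ of $E$ meets the coset $e+\g_{x,0+}$ in a single $G_{x,0+}$-orbit. Every other nilpotent orbit meeting this coset has larger dimension. Every nilpotent orbit is of the form $\OO(x,e)$.
\end{fact}

Put $b(x,e)=b(\OO(x,e))$. Since $p$ is large, the decomposition $\g=\g^E\oplus[E_-,\g]$ is compatible with the lattices $\g_{x,r}$, and $\ad(E)$ preserves $x$-depth on the second summand. This has two consequences.

First, $\dim\OO(x,e)$ is the rank of $\ad(e)$ on $\bigoplus_{0\le r<1}\g_{x,r}/\g_{x,r+}$. So $b(x,e)$ depends only on $x$ and the geometric orbit of $e$, and the condition $b(x,e)\ge b$ is Zariski closed in $e$.

Second, the images of $\g_{x,0}$ and $\g_{x,0+}$ in $\g/\g^E$ are dual lattices, with index $|\mathsf g_x/\mathsf g_x^e|$. Therefore
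\begin{equation}\label{eq:lead}
\frac{\mu_{\OO(x,e)}(e+\g_{x,0+})}{\vol(\g_{x,0+})}=|\mathsf g_x^e|^{1/2}.
\end{equation}

The next result is Waldspurger's version of a theorem of Arthur \cite{Ar}. It is a consequence of the local trace formula \cite{W3}. See also \cite{W5} for its form on the group, which transfers by $\exp$ to the functions that we use.

\begin{fact}\label{f:wt}
Suppose that $f\in C_c^\infty(\g)$ is \emph{very cuspidal}, meaning that $\int_{\mathfrak u}f(Y+N)\,dN=0$ for every proper parabolic subalgebra $\m\oplus\mathfrak u$ and every $Y\in\m$. Then the iterated integral
\[
\Theta_f(h)=\int_{A_G\backslash G}\int_\g f(\Ad(g)^{-1}X)h(X)\,dX\,dg
\]
converges. The distribution $\Theta_f$ is a locally integrable function, locally constant on $\g^{\mathrm{rss}}$. If $X\in\g^{\mathrm{rss}}$ is elliptic in $\m$, then
\[
\Theta_f(X)=(-1)^{a(M)}\int_{A_M\backslash G}f(\Ad(g)^{-1}X)v_M(g)\,dg.
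\]
Here $v_M$ is Arthur's weight, suitably normalised, for a special maximal compact subgroup $K$ in good position. It is left $M$-invariant, right $K$-invariant, and $O\bigl((1+\log\|g\|)^{a(M)}\bigr)$; and $v_G=1$.
\end{fact}

\begin{fact}\label{f:exp}
\hfill
\begin{enumerate}
\item \textup{(\cite[\S7.1]{Sp2}, with $\Gamma=0$ and $r$ small and positive.)} Let $Z$ be good, with centraliser $H$. For each $\theta\in\Jh(G)$ there is a unique $\theta^Z\in\Jh(H)$ such that $\theta(Z+Y)=\theta^Z(Y)$ for all $Y\in\h_{0+}\cap\h^{\mathrm{rss}}$.
\item \textup{(\cite{De1,AK,W6}.)} Let $\pi$ be a depth-$0$ representation of finite length, and let $\gamma$ be absolutely semisimple, with connected centraliser $H$. There are unique numbers $c_\OO(\pi,\gamma)$, indexed by the nilpotent orbits in $\h$, such that
\[
\Theta_\pi(\gamma\exp Y)=\sum_\OO c_\OO(\pi,\gamma)\hat\mu_\OO(Y)
\quad\text{for all }Y\in\h_{0+}\cap\h^{\mathrm{rss}}.
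\]
\end{enumerate}
\end{fact}

Finally, we need a result on a finite reductive group $\mathsf G$. For a nilpotent element $e$, let $\gamma_e$ be the generalised Gelfand--Graev character, pulled back by $\exp$. Let $U(e)$ be the union of the geometric nilpotent orbits whose closures contain $e$.

\begin{fact}[{\cite[Proposition 2.5 and \S\S6, 8]{Lu2}; see also \cite[\S2]{GM}}]\label{f:ggg}
Both $\sT\gamma_e$ and $\sD\gamma_e$ are supported in $U(e)$. On the geometric orbit of $e$, the support of $\sT\gamma_e$ is exactly the rational orbit of $-e$.
\end{fact}

\begin{lem}\label{lem:TD}
The operator $\sT$ is invertible. For every geometric nilpotent orbit, $\sT\sD$ preserves the space of functions supported on that orbit.
\end{lem}

\begin{proof}
By Fact \ref{f:ggg}, the functions $\sT\gamma_e$, for $e$ in a set of representatives of the rational orbits, form a triangular basis. So the $\gamma_e$ form a basis, and $\sT$ is invertible.

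Let $U$ be an open union of geometric orbits. By counting dimensions, both $(\sT\gamma_e)_{e\in U}$ and $(\sD\gamma_e)_{e\in U}$ are bases for the functions supported in $U$. Hence $\sT\sD$ preserves this space. Being symmetric, it also preserves the annihilator, which consists of the functions supported off $U$. Every orbit is the intersection of an open and a closed union of orbits, so the result follows.
\end{proof}

\section{Reductions of invariant distributions}\label{sec:families}

\subsection{Compatible families}

\begin{defn}
A \emph{compatible family} is a $G$-equivariant family $\phi=(\phi_x)_{x\in\mathcal B(G)}$ of functions $\phi_x\colon\mathsf N_x\to\mathbb C$ such that $\phi_y=\Res_{\mathsf G_y}\phi_x$ whenever $x$ lies in the closure of the facet of $y$. Write $\cC(G)$ for the space of compatible families, and $\cC(G)_{\ge b}$ for the subspace of those such that $\phi_x(e)=0$ whenever $b(x,e)<b$.
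\end{defn}

A family is determined by its members on one closed chamber. Thus $\cC(G)$ is the solution space of a finite linear system built from Harish-Chandra restriction. The operators $\sT$ and $\sD$ act on it, and Lemma \ref{lem:TD} gives
\begin{equation}\label{eq:TD}
\sT\,\cC(G)_{\ge b}=\sD\,\cC(G)_{\ge b}.
\end{equation}

For an invariant distribution $\Theta$ on $\g$, define a function $\Theta_x$ on $\mathsf g_x$ by
\[
\Theta_x(X)=\Theta(1_{X+\g_{x,0+}})/\vol(\g_{x,0+}).
\]
The restrictions of the $\Theta_x$ to the $\mathsf N_x$ form a compatible family $\rho(\Theta)$. Passing from $\Theta$ to $\Theta_x$ commutes with Fourier transforms. If $\mu\in J$, then $\mu_x$ is supported in $\mathsf N_x$, so
\begin{equation}\label{eq:rhoT}
\rho(\hat\mu)=\sT\rho(\mu).
\end{equation}
Our goal is to compute the families $m_\OO=\rho(\mu_\OO)$.

\begin{lem}\label{lem:inj}
The map $\rho$ is injective on $J$ and on $\Jh$. An element $\mu\in J$ lies in $J_{\ge b}$ if and only if $\rho(\mu)\in\cC(G)_{\ge b}$.
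\end{lem}

\begin{proof}
Let $\mu\ne0$, and let $\OO$ be an orbit of least degree occurring in $\mu$. By Fact \ref{f:lift}, $\mu_x(e)$ vanishes when $b(x,e)<b(\OO)$, and does not vanish when $\OO(x,e)=\OO$. This proves the statements about $J$. For $\Jh$, use \eqref{eq:rhoT} and Lemma \ref{lem:TD}.
\end{proof}

Let $\cK(G)\subseteq\cC(G)$ be the space of families that vanish away from the vertices. Their members are cuspidal. Taking the cuspidal part at each vertex gives a projection $\kappa\colon\cC(G)\to\cK(G)$. We equip $\cK(G)$ with the inner product
\[
(\phi,\psi)_G=\sum_v[G_v:A_GG_{v,0+}]^{-1}\sum_{e\in\mathsf N_v}\phi_v(e)\overline{\psi_v(e)},
\]
where $v$ runs over representatives for the $G$-orbits of vertices.

Let $M$ be a Levi subgroup. For $x\in\mathcal B(M)$, put $(r_M\phi)_x=\Res_{\mathsf M_x}\phi_x$. Since restriction is transitive and independent of the parabolic, this is locally constant, hence constant, on each facet of $\mathcal B(M)$. For the same reason $r_M\phi$ belongs to $\cC(M)$.

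\begin{defn}
The \emph{$M$-component} of $\phi\in\cC(G)$ is $\kappa_M\phi=\kappa(r_M\phi)\in\cK(M)$. For a distribution $\Theta$, we abbreviate $\kappa_M\rho(\Theta)$ to $\kappa_M\Theta$, and $\kappa\rho(\Theta)$ to $\kappa\Theta$.
\end{defn}

The map $\kappa_M$ commutes with $\sT$, and its image is fixed by $W(M)$.

A family is determined by its components. Indeed, let $\phi\ne0$, and choose $x$ in a facet of largest dimension with $\phi_x\ne0$. Then $\phi_x$ is cuspidal. There is a Levi subgroup $M$ such that $x$ lies in a vertex of $M$ and $\mathsf M_x=\mathsf G_x$, and then $(\kappa_M\phi)_x=\phi_x\ne0$.

\subsection{Descent}

Every Levi subgroup $M$ is the centraliser of a good element. For example, take $d\lambda(1)$, where $\lambda$ is the sum of the coroots in the unipotent radical of a parabolic subgroup with Levi component $M$.

\begin{lem}\label{lem:descent}
\hfill
\begin{enumerate}
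\item In the situation of Fact \ref{f:exp}(1), we have $(\theta^Z)_x(e)=\theta_x(Z+e)$ for all $x\in\mathcal B(H)$ and all nilpotent $e\in\mathsf h_x$.
\item If moreover $H=M$ is a Levi subgroup, then $\rho(\theta^Z)=r_M\rho(\theta)$. In particular, $\kappa_M\theta=\kappa(\theta^Z)$.
\item In the situation of Fact \ref{f:exp}(2), for $x\in\mathcal B(H)$ and nilpotent $e\in\mathsf h_x$, the average of $\Theta_\pi(\gamma\exp Y)$ over $Y\in e+\h_{x,0+}$ is the trace of $\pi(\gamma\exp e)$ on $\pi^{G_{x,0+}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is a standard approximation argument. The decomposition $\g=\h\oplus\h^\perp$ is compatible with the lattices at $x$. Consider the map
\[
\h^\perp_{x,0+}\times(e+\h_{x,0+})\to Z+e+\g_{x,0+},\qquad(W,Y)\mapsto\Ad(\exp W)(Z+Y).
\]
Changing $(W,Y)$ by $(W',Y')$ of depth $s>0$ changes the image by $[W',Z+Y]+Y'$, modulo $\g_{x,s+}$. The eigenvalues of $\ad(Z+Y)$ on $\h^\perp$ are units, so it is invertible on each $\h^\perp_{x,s}$. By induction on $s$, our map is bijective modulo depth $s$ for every $s$. It is therefore a measure-preserving bijection. Now use the invariance of $\theta$.

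(2) Let $\mathsf m_x\oplus\mathsf u$ be a parabolic subalgebra of $\mathsf g_x$. All elements of $Z+e+\mathsf u$ are conjugate, so $\theta_x(Z+e)=(\Res_{\mathsf M_x}\theta_x)(Z+e)$, where restriction is defined on all of $\mathsf m_x$ by the same formula as before. If $\theta=\hat\mu$, then $\Res_{\mathsf M_x}\theta_x$ is the Fourier transform of $\Res_{\mathsf M_x}\mu_x$, which has nilpotent support. So it is invariant under translation by the central element $Z$.

(3) Argue as in (1) with the map $(W,Y)\mapsto\exp(W)\gamma\exp(Y)\exp(-W)$, using that $\Ad(\gamma\exp Y)-1$ has unit eigenvalues on $\h^\perp$. This identifies the average with that of $\Theta_\pi$ over $\gamma\exp(e)G_{x,0+}$, which is the stated trace.
\end{proof}

\subsection{Distributions with prescribed components}

For $\phi\in\cK(G)$ and a vertex $v$, let $\dot\phi_v$ be the inflation of $\phi_v$ to $\g_{v,0}$, extended by $0$. Put
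\[
f_\phi=\sum_v\vol(G_v/A_G)^{-1}\dot\phi_v,
\]
summing over representatives for the $G$-orbits of vertices. This function lies in $\mathcal D_{0+}$ and is supported in $\g_{0+}$. By our choice of measures, every invariant distribution $\Theta$ satisfies
\begin{equation}\label{eq:pair}
\Theta(\overline{f_\phi})=(\kappa\Theta,\phi)_G.
\end{equation}

A proper parabolic subalgebra of $\g$ and its nilradical meet $\g_{v,0}$ in sets whose images in $\mathsf g_v$ are a proper parabolic subalgebra and its nilradical. So $f_\phi$ is very cuspidal, and its non-elliptic orbital integrals vanish. By \eqref{eq:pair} and the Weyl integration formula,
\begin{equation}\label{eq:ell}
\text{$\kappa\theta$ depends only on the values of $\theta\in\Jh$ at elliptic elements of $\g_{0+}$.}
\end{equation}

\begin{lem}\label{lem:theta}
For each $\phi\in\cK(G)$, there is a unique $\theta_\phi\in\Jh$ with $\rho(\theta_\phi)=\phi$. It agrees with $\Theta_{f_\phi}$ on $\g_{0+}$.
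\end{lem}

\begin{proof}
The distribution $\Theta=\Theta_{f_\phi}$ is the sum of the $\dot\phi_v$ over all vertices $v$. So its inverse Fourier transform is supported in $\g_0$. A test function supported in $\g_{0+}$ has its Fourier transform in $\mathcal D_0$. By Fact \ref{f:hom}, $\Theta$ agrees on $\g_{0+}$ with an element of $\Jh$.

Suppose that $x\notin v$. The images of $\g_{x,0}\cap\g_{v,0}$ and $\g_{x,0+}\cap\g_{v,0}$ in $\mathsf g_v$ are a proper parabolic subalgebra and its nilradical. By cuspidality, $\dot\phi_v$ has integral $0$ over every coset of $\g_{x,0+}$ in $\g_{x,0}$. Hence $\rho(\Theta)=\phi$. Uniqueness follows from Lemma \ref{lem:inj}.
\end{proof}

\begin{prop}\label{prop:structure}
Put $\Jh^{\,j}=\{\theta\in\Jh:\kappa_M\theta=0\text{ whenever }a(M)<j\}$.
\begin{enumerate}
\item The map $\rho$ carries each of $J$ and $\Jh$ isomorphically onto $\cC(G)$.
\item The space $\Jh^{\,j}$ is spanned by the $\Ind_L\theta_\psi$ with $a(L)\ge j$ and $\psi\in\cK(L)$.
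\item If $\theta\in\Jh^{\,j}$ and $a(M)\le j$, then $\theta^\natural$ and $(\theta_{\kappa_M\theta})^\natural$ agree at the elements of $\g^{\mathrm{rss}}$ that are elliptic in $\m$.
\item The space $\Jh^{\,j}$ is a graded subspace of $\Jh$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z$ be good with centraliser $M$. By Lemma \ref{lem:descent}(2) and \eqref{eq:ell}, $\kappa_M\theta$ is determined by the values $\theta(Z+Y)$ for $Y\in\m_{0+}$ elliptic. For such $Y$, the element $Z+Y$ is regular in $\g$ and elliptic in $\m$, and $|D_G(Z+Y)|=|D_M(Y)|$. So \eqref{eq:ind} shows that $\kappa_M(\Ind_L\theta_\psi)=0$ unless $M$ is conjugate to a subgroup of $L$. Since $\theta_\psi$ is invariant under central translations, it also shows that
\[
\kappa_L(\Ind_L\theta_\psi)=\sum_{w\in W(L)}w\psi.
\]

Now let $\phi\in\cC(G)$ satisfy $\kappa_M\phi=0$ for $a(M)<j$. Subtract from it the families $|W(L)|^{-1}\rho(\Ind_L\theta_{\kappa_L\phi})$, one for each conjugacy class of $L$ with $a(L)=j$. The result satisfies the same condition with $j+1$ in place of $j$. A family is determined by its components, so repeating this eventually gives $0$. With Lemma \ref{lem:inj} and \eqref{eq:rhoT}, this proves (1) and (2).

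By (2), it suffices to check (3) for $\theta=\Ind_L\theta_\psi$ with $a(L)\ge j$. If $L$ is not conjugate to $M$, then both sides vanish. If $L=M$, then both sides are $\sum_{w\in W(M)}\theta_\psi^\natural\circ\Ad(w)$.

By \eqref{eq:ell}, $\theta_\psi$ vanishes on the elliptic set only if $\psi=0$. So (3) and induction on $j$ show that $\Jh^{\,j}$ consists of those $\theta$ that vanish at all elements elliptic in some $\m$ with $a(M)<j$. This condition is preserved by scaling by $\varpi^2$, which gives (4).
\end{proof}

\begin{defn}
For a Levi subgroup $M$, put $\cK(M)_b=\kappa(\Jh(M)_b)$.
\end{defn}

Apply Proposition \ref{prop:structure} to $M$. The kernel of $\kappa$ on $\Jh(M)$ is graded, so $\cK(M)=\bigoplus_b\cK(M)_b$. Moreover, $\psi$ lies in $\cK(M)_b$ if and only if $\theta_\psi^\natural$ is homogeneous of degree $b$ on the elliptic set, or equivalently on its intersection with $\m_{0+}$. Parts (3) and (4) for $G$ now give the following.

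\begin{cor}\label{cor:first}
If $\theta\in\Jh^{\,j}\cap\Jh_{>b}$ and $a(M)=j$, then $\kappa_M\theta\in\cK(M)_{>b}$.
\end{cor}

\section{Orthogonality relations}\label{sec:orth}

\subsection{The elliptic component}

On the elliptic set, $\theta_\phi$ is both a combination of the $\hat\mu_\OO$ and an orbital integral. So it has two homogeneous expansions, and we compare them.

\begin{thm}\label{thm:A}
The subspaces $\cK(G)_b$ are mutually orthogonal, and each is preserved by $\sT$. Consequently, if $\dim\OO\ne\dim\OO'$, then
\[
\sum_T\frac1{|N_G(T)/T|\vol(T/A_G)}\int_{\mathfrak t\cap\g_{0+}}\hat\mu_\OO^\natural(X)\,\overline{\hat\mu_{\OO'}^\natural(X)}\,dX=0,
\]
where $T$ runs over the conjugacy classes of elliptic maximal tori.
\end{thm}

\begin{proof}
Write $\cK=\cK(G)$, and put $\cK'_c=\kappa(J_c)$. By \eqref{eq:rhoT}, we have $\cK'_c=\sT^{-1}\cK_c$, so $\cK=\bigoplus_c\cK'_c$. Let $E_b$ be the orthogonal complement of $\bigoplus_{c\ne b}\cK'_c$. Then also $\cK=\bigoplus_bE_b$.

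Let $\phi\in E_b$. The measures $\mu_\OO$ are real, so \eqref{eq:pair} gives $\mu_\OO(f_\phi)=0$ whenever $b(\OO)\ne b$. Let $X\in\g_{0+}$ be elliptic, with centraliser $T$. Lemma \ref{lem:theta} and Facts \ref{f:wt} and \ref{f:hom} give
\begin{equation}\label{eq:two}
\theta_\phi^\natural(X)=\vol(T/A_G)\,I_X(f_\phi)=\vol(T/A_G)\sum_{b(\OO)=b}\Gamma_\OO(X)\mu_\OO(f_\phi).
\end{equation}
This is homogeneous of degree $b$, so $\phi\in\cK_b$. Thus $E_b\subseteq\cK_b$ for all $b$, which forces $E_b=\cK_b$. That is,
\begin{equation}\label{eq:biorth}
\cK_b\perp\cK'_c\quad\text{for }b\ne c.
\end{equation}

By Lemma \ref{lem:inj} and Proposition \ref{prop:structure}(1), we have $\rho(J_{\ge c})=\cC(G)_{\ge c}$. Also $\kappa\sD=\pm\kappa$, because the groups $\mathsf G_v$ at the vertices all have the same semisimple split rank. Applying $\kappa$ to \eqref{eq:TD} therefore gives $\cK_{\ge c}=\cK'_{\ge c}$.

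By \eqref{eq:biorth}, it follows that $\cK_c\perp\cK_b$ for $c>b$. So the $\cK_b$ are mutually orthogonal. A second use of \eqref{eq:biorth} gives $\cK'_c=\cK_c$, so $\sT$ preserves $\cK_c$.

Finally, put $\phi=\kappa\hat\mu_{\OO'}$. Then $\hat\mu_{\OO'}=\theta_\phi$ on the elliptic set, by Proposition \ref{prop:structure}(3). By the first equality of \eqref{eq:two} and the Weyl integration formula, the sum in the statement is $\hat\mu_\OO(\overline{f_\phi})=(\kappa\hat\mu_\OO,\kappa\hat\mu_{\OO'})_G=0$.
\end{proof}

\subsection{The other components}

The components of a homogeneous distribution need not be homogeneous. However, their degrees are bounded on one side.

\begin{thm}\label{thm:B}
For every Levi subgroup $M$ and every $b$, we have $\kappa_M(\Jh_b)\subseteq\cK(M)_{\le b}$.
\end{thm}

\begin{proof}
Fix a good element $Z$ with centraliser $M$, and an elliptic element $Y\in\m_{0+}$. For $\theta\in\Jh$, write $\theta^Z=\sum_c\theta^Z_c$ with $\theta^Z_c\in\Jh(M)_c$, and put $\lambda_c(\theta)=(\theta^Z_c)^\natural(Y)$. Let $\nabla$ be the operator on $\Jh$ that is $q^{-2b}$ on $\Jh_b$. For integers $n\ge1$ and $i\ge0$, we have
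\begin{equation}\label{eq:double}
\theta^\natural\bigl(\varpi^{2n}(Z+\varpi^{2i}Y)\bigr)=\sum_cq^{-2ic}\lambda_c(\nabla^n\theta).
\end{equation}
We claim that, for every $\theta\in\Jh$ and every $c$,
\begin{equation}\label{eq:claim}
\lambda_c(\nabla^n\theta)=O\bigl(n^{a(M)}q^{-2nc}\bigr)\quad\text{as }n\to\infty.
\end{equation}

Grant this, and take $\theta\in\Jh_b$. The left side of \eqref{eq:claim} is then $q^{-2nb}\lambda_c(\theta)$, so $\lambda_c(\theta)=0$ for $c>b$. Since $Y$ was arbitrary, \eqref{eq:ell} gives $\kappa(\theta^Z_c)=0$ for $c>b$. The theorem then follows from Lemma \ref{lem:descent}(2).

By Proposition \ref{prop:structure}(2), it suffices to prove \eqref{eq:claim} for $\theta=\Ind_L\theta_\psi$. By \eqref{eq:ind}, the left side of \eqref{eq:double} is then a sum over a finite set that is independent of $n$ and $i$. Consider one term. After conjugating $(M,Z,Y)$, we have $M\subseteq L$, and the term is
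\[
\theta_\psi^\natural(sZ+s\varpi^{2i}Y),\qquad\text{where }s=\varpi^{2n}.
\]
The argument lies in $\mathfrak l_{0+}$. So, by Lemma \ref{lem:theta} and Fact \ref{f:wt} for $L$, the term is a weighted orbital integral of $f_\psi$.

Choose a parabolic subgroup $MU$ of $L$. For $X\in\m$, put $\delta(X)=\det(\ad X|_{\mathfrak u})$, so that $|D_L|^{1/2}=|\delta|\,|D_M|^{1/2}$. If $\delta(X)\ne0$, then $u\mapsto\Ad(u)^{-1}X-X$ is a bijection $U\to\mathfrak u$ with Jacobian $|\delta(X)|$. Its inverse $N\mapsto u(X,N)$ is polynomial in $X$, $N$ and $\delta(X)^{-1}$. Define a function $F_n$ on $\m$ by
\[
F_n(Y')=\int_K\int_{\mathfrak u}f_\psi\bigl(\Ad(g)^{-1}(sZ+Y'+N)\bigr)\,v_M\bigl(u(sZ+Y',N)\bigr)\,dN\,dg
\]
for $Y'\in s\m_{0+}$, and $F_n(Y')=0$ otherwise. Here $K$ and $v_M$ are taken in $L$.

The set $s\m_{0+}$ is open, closed and $M$-invariant, and $|\delta(sZ+Y')|=|s|^{\dim U}$ on it. On the support of the integrand, $(Y',N)$ stays in a compact set that is independent of $n$. Hence $\log\|u(sZ+Y',N)\|=O(n)$ there. It follows that the $F_n$ are locally constant, are supported in a fixed compact set, and have supremum $O(n^{a(M)})$. Nilpotent orbital integrals on $\m$ are Radon measures \cite{RR}, so
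\begin{equation}\label{eq:log}
\mu_\OO(F_n)=O(n^{a(M)})\quad\text{for every nilpotent orbit }\OO\subseteq\m.
\end{equation}

Now use the decomposition $L=MUK$ and the invariance properties of $v_M$. They show that our term is a constant, independent of $n$ and $i$, times the orbital integral $I_{s\varpi^{2i}Y}(F_n)$ on $\m$. For fixed $n$ and all sufficiently large $i$, this orbital integral equals
\[
\sum_{\OO\subseteq\m}q^{-2(n+i)b(\OO)}\,\Gamma_\OO(Y)\,\mu_\OO(F_n).
\]
Add up the terms, and compare coefficients of $q^{-2ic}$ with \eqref{eq:double}. Then \eqref{eq:log} gives \eqref{eq:claim}.
\end{proof}

\section{Computation of nilpotent orbital integrals}\label{sec:main}

\subsection{The orthogonalisation}

Let $M$ run over representatives for the conjugacy classes of Levi subgroups. For $\varepsilon>0$, define an inner product on $\cC(G)$ by
\begin{equation}\label{eq:form}
(\phi,\psi)_\varepsilon=\sum_M\varepsilon^{a(M)}(\kappa_M\phi,\kappa_M\psi)_M.
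\end{equation}

It is useful to allow perturbations. Put $\kappa^j=(\kappa_M)_{a(M)=j}$. A family of inner products on a subspace of $\cC(G)$ is \emph{admissible} if it has the form $\sum_j\varepsilon^jB_{j,\varepsilon}(\kappa^j\phi,\kappa^j\psi)$, where, as $\varepsilon\to0$,
\[
B_{j,\varepsilon}\to B_j=\sum_{a(M)=j}c_M(\cdot,\cdot)_M\quad\text{for some constants }c_M>0.
\]
We transport these notions to $J$ and to $\Jh$ by $\rho$.

\begin{prop}\label{prop:GS}
Let $V$ be a graded subspace of $J$ or of $\Jh$, with an admissible family of inner products, and let $v\in V_b$. Put
\[
U=V_{>b},\qquad U^j=\{u\in U:\kappa^iu=0\text{ for all }i<j\}.
\]
\begin{enumerate}
\item The vector $v$ is the unique $v'\in v+U$ such that $B_j(\kappa^jv',\kappa^ju)=0$ for all $j$ and all $u\in U^j$.
\item The shortest vector in $v+U$ tends to $v$ as $\varepsilon\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
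Suppose first that $V\subseteq\Jh$. Let $u\in U^j$ and $a(M)=j$. Then $\kappa_Mv\in\cK(M)_{\le b}$ by Theorem \ref{thm:B}, and $\kappa_Mu\in\cK(M)_{>b}$ by Corollary \ref{cor:first}. The same containments hold if $V\subseteq J$, because $\kappa_M\mu=\sT^{-1}\kappa_M\hat\mu$, and $\sT$ preserves the grading of $\cK(M)$ by Theorem \ref{thm:A}. The orthogonality in that theorem now gives $B_j(\kappa^jv,\kappa^ju)=0$.

If $v+u$ were another solution, with $u\ne0$, take the largest $j$ with $u\in U^j$. Then $B_j(\kappa^ju,\kappa^ju)=0$, although $\kappa^ju\ne0$. This contradiction proves (1).

For (2), choose a basis $(u_i)$ of $U$ and integers $j(i)$ with two properties. First, $U^j$ is spanned by the $u_i$ with $j(i)\ge j$. Second, the vectors $\kappa^ju_i$ with $j(i)=j$ are orthonormal for $B_j$. The shortest vector is $v+\sum_i\alpha_iu_i$, where
\[
\sum_i\alpha_i\,\varepsilon^{-j(l)}(u_i,u_l)_\varepsilon=-\varepsilon^{-j(l)}(v,u_l)_\varepsilon\quad\text{for all }l.
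\]
As $\varepsilon\to0$, the coefficient of $\alpha_i$ tends to $B_{j(l)}(\kappa^{j(l)}u_i,\kappa^{j(l)}u_l)$. This is $0$ if $j(i)>j(l)$, and is $\delta_{il}$ if $j(i)=j(l)$. So the matrix of the system tends to a unitriangular matrix. The right side tends to $0$ by (1). Hence every $\alpha_i$ tends to $0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\OO$ be a nilpotent orbit in $\g$. Let $\mathcal A_\OO$ be the set of compatible families $\phi$ such that, for all pairs $(x,e)$ with $\dim\OO(x,e)\ge\dim\OO$,
\[
\phi_x(e)=\begin{cases}|\mathsf g_x^e|^{1/2}&\text{if }\OO(x,e)=\OO,\\0&\text{otherwise.}\end{cases}
\]
Then $\mathcal A_\OO$ is a non-empty affine space. If $\phi^\varepsilon$ is its shortest vector for the inner product \eqref{eq:form}, then
\[
\frac{\mu_\OO(e+\g_{x,0+})}{\vol(\g_{x,0+})}=\lim_{\varepsilon\to0}\phi^\varepsilon_x(e)
\quad\text{for all }x\in\mathcal B(G)\text{ and }e\in\mathsf N_x.
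\]
\end{thm}

\begin{proof}
Fact \ref{f:lift} and \eqref{eq:lead} show that $m_\OO\in\mathcal A_\OO$. Lemma \ref{lem:inj} and Proposition \ref{prop:structure}(1) then show that $\mathcal A_\OO=\rho(\mu_\OO+J_{>b(\OO)})$. Apply Proposition \ref{prop:GS}(2) with $V=J$.
\end{proof}

One can avoid the limit by solving the linear system of Proposition \ref{prop:GS}(1). In either form, the inputs are the labelling $(x,e)\mapsto\OO(x,e)$, the stabilisers of facets with their actions on nilpotent orbits, and the orbit sizes and Harish-Chandra restrictions for the finite groups $\mathsf G_x$.

\subsection{Split groups and the affine Weyl group}

In this subsection only, suppose that $G$ is split. Let $X_*$ be the cocharacter lattice, $Q$ the coroot lattice, and $W$ the Weyl group. For $x$ in the standard apartment, the stabiliser $W_x$ of $x$ in $Q\rtimes W$ is the Weyl group of $\mathsf G_x$. For $w\in W_x$, let $Q_w$ be the corresponding Green function on $\mathsf N_x$. For a class function $\chi$ on $W_x$, put
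\[
R_\chi=|W_x|^{-1}\sum_{w\in W_x}\chi(w)Q_w.
\]

We recall the following from \cite{DM}, \cite{Sh} and \cite[\S24]{Lu1}.
\begin{itemize}
\item The map $\chi\mapsto R_\chi$ commutes with induction and restriction, and $\sD R_\chi=R_{\chi\otimes\mathrm{sgn}}$.
\item We have $|\mathsf G_x|^{-1}\sum_eR_\chi(e)\overline{R_{\chi'}(e)}=|W_x|^{-1}\sum_w\chi(w)\overline{\chi'(w)}/\det(q-w)$, where the determinant is that of the linear part on $X_*$.
\item For $E$ irreducible, $R_E$ is supported on the closure of its Springer orbit $C_E$. The restrictions of the $R_E$ to the $C_E$, extended by $0$, form a basis for the span of the Green functions.
\end{itemize}

Let $\cW$ be the space of functions on the finite-order elements of $Q\rtimes W$ that are invariant under conjugation by $X_*\rtimes W$. For $\chi\in\cW$, the functions $R_{\chi|W_x}$ define a compatible family, and hence an element $\vartheta_\chi\in\Jh$. Every family whose members are spanned by Green functions arises in this way from a unique $\chi$.

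Let $\cW_{\ge b}$ consist of those $\chi$ such that $\chi|_{W_x}$ is orthogonal to $E\otimes\mathrm{sgn}$ whenever $b(x,C_E)<b$. For $w\in W$, the elements $\lambda w$ of finite order have $\lambda\in Q\cap(1-w)(X_*\otimes\mathbb Q)$. Let $Y_w$ be the finite quotient of this lattice by $(1-w)X_*$. For $0\le t<1$, put
\[
\langle\chi,\chi'\rangle_{q,t}=\frac1{|W|}\sum_{w\in W}\frac{\det(1-tw)}{\det(q-w)}\cdot\frac1{|Y_w|}\sum_{\lambda\in Y_w}\chi(\lambda w)\overline{\chi'(\lambda w)}.
\]

\begin{thm}\label{thm:weyl}
Let $\chi\in\cW_{\ge b}$, and let $\chi^t$ be its projection on the orthogonal complement of $\cW_{\ge b+1}$ for $\langle\cdot,\cdot\rangle_{q,t}$. Then $\chi^1=\lim_{t\to1}\chi^t$ exists, and $\vartheta_{\chi^1}$ is the degree-$b$ part of $\vartheta_\chi$. The matrix of $\chi\mapsto\chi^1$ is given by rational functions of $q$ that depend only on the root datum.
\end{thm}

Since $\chi-\chi^1\in\cW_{\ge b+1}$, iterating gives all the homogeneous parts of $\vartheta_\chi$.

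\begin{proof}
By \eqref{eq:TD} and \eqref{eq:rhoT}, we have $\rho(\Jh_{\ge b})=\sD\,\cC(G)_{\ge b}$. The condition $b(x,e)\ge b$ is closed, so the recalled facts show that $\vartheta_\chi\in\Jh_{\ge b}$ if and only if $\chi\in\cW_{\ge b}$.

We next show that $V=\{\vartheta_\chi:\chi\in\cW\}$ is graded. Orthogonal projection on the span of the Green functions commutes with induction and restriction, and preserves the functions supported on each geometric orbit. It therefore defines a projection $\mathrm{pr}\colon\Jh\to V$ that is self-adjoint for \eqref{eq:form} and preserves each $\Jh_{\ge c}$. For $v\in\Jh_c$, it carries the shortest vector of $v+\Jh_{>c}$ to the shortest vector of $\mathrm{pr}(v)+\Jh_{>c}$. By Proposition \ref{prop:GS}(2), letting $\varepsilon\to0$ shows that $\mathrm{pr}(v)\in\Jh_c$. So $V$ is graded.

We now compute $(\kappa_M\vartheta_\chi,\kappa_M\vartheta_{\chi'})_M$ for a standard Levi subgroup $M$. At a vertex $v$ of $M$, the function $Q_w$ is cuspidal if $w$ is elliptic in $W_v$, and is induced otherwise. Each elliptic element of the affine Weyl group of $M$ fixes exactly one vertex. So, up to a positive constant depending on $M$, the inner product is a sum over the $(X_*\rtimes W_M)$-classes of elliptic elements $\lambda w$. The summand is $(\chi\overline{\chi'})(\lambda w)/\det(q-w)$, divided by the order of the centraliser modulo $X_*(A_M)$. This sum equals
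\[
\frac1{|W_M|}\sum_{w\in W_M\text{ elliptic}}\frac1{\det(q-w)}\sum_{\lambda\in Y_w}(\chi\overline{\chi'})(\lambda w).
\]
Let $Q_M$ be the coroot lattice of $M$, and put $X'=X_*/X_*(A_M)$. For $w$ elliptic in $W_M$, we have $Y_w=Q_M/(1-w)X_*$, so
\[
\lim_{t\to1}(1-t)^{-\dim A_M}\det(1-tw)=\det(1-w\mid X')=[X':Q_M]\,|Y_w|.
\]
The index depends only on $M$. Hence $\varepsilon^{-\dim A_G}\langle\cdot,\cdot\rangle_{q,1-\varepsilon}$ is an admissible family on $V$, and Proposition \ref{prop:GS}(2) gives the first assertion.

For this family, the subspaces $U^j$ are defined over $\mathbb Q$ and depend only on the root datum. The forms $B_j$ have coefficients in $\mathbb Q(q)$. So the last assertion follows by applying Cramer's rule to the system of Proposition \ref{prop:GS}(1).
\end{proof}

\begin{exa}
For $G=\operatorname{GL}_n$, every $Y_w$ is trivial, and $\cW$ is the space of symmetric functions of degree $n$. Our form is $q^{-n}$ times Macdonald's form with parameters $(t,q^{-1})$. The orthogonalisation produces the functions $\omega P_\lambda(t,q^{-1})$, which tend to $h_{\lambda'}$ as $t\to1$ \cite[Ch.~VI]{Ma}. This recovers Howe's description of the $\hat\mu_\OO$ by induced characters \cite{Ho}.
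\end{exa}

\begin{exa}
Let $G$ be simple and simply laced, and let $\chi(\lambda w)=\tr(w)$. Then $\chi\in\cW_{\ge b}$, where $b$ is the degree of the minimal orbit, and $\cW_{\ge b+1}$ consists of the constants. So $\chi^1=\chi-\alpha$, where
\[
\alpha=\sum_{w\in W}\frac{\det(1-w)\tr(w)}{\det(q-w)}\Big/\sum_{w\in W}\frac{\det(1-w)}{\det(q-w)}.
\]
In type $\mathsf D_4$, the elliptic classes have sizes $32$, $12$ and $1$, and characteristic polynomials $(q^3+1)(q+1)$, $(q^2+1)^2$ and $(q+1)^4$. This gives $\alpha=-(q^2+1)^2(q-1)/(q^5-1)$. At a hyperspecial point $x$, we have $R_\chi(0)=q(q^2+1)^2$, so
\[
(\vartheta_{\chi^1})_x(0)=\frac{(q^6-1)(q^2+1)^2}{q^5-1}.
\]
This can be checked directly. The minimal orbit $\OO$ is a $10$-dimensional cone, and its reduction has $N=(q^6-1)(q^2+1)^2$ points. Summing a geometric series with \eqref{eq:lead} gives $(\hat\mu_\OO)_x(0)=N/(q^5-1)$.
\end{exa}

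\section{Characters and Shalika germs}\label{sec:apps}

For a connected reductive group $H$, choose for each nilpotent orbit $\OO\subseteq\h$ a pair $(x_\OO,e_\OO)$ with $\OO(x_\OO,e_\OO)=\OO$. For $\tau\in\cC(H)$, put
\[
a_\OO(\tau)=|\mathsf h_{x_\OO}^{e_\OO}|^{-1/2}\,(\sT^{-1}\tau_{x_\OO})(e_\OO),
\qquad
P^H_{\OO,\OO'}=|\mathsf h_{x_\OO}^{e_\OO}|^{-1/2}\,(m_{\OO'})_{x_\OO}(e_\OO).
\]
The matrix $P^H$ is unitriangular, and Theorem \ref{thm:main} computes it. By \eqref{eq:rhoT},
\begin{equation}\label{eq:solve}
\rho\Bigl(\sum_\OO c_\OO\hat\mu_\OO\Bigr)=\tau\quad\text{implies}\quad c=(P^H)^{-1}a(\tau).
\end{equation}

\subsection{Characters}

\begin{thm}\label{thm:char}
Let $\pi$ be a depth-$0$ representation of $G$ of finite length. Let $\gamma$ be absolutely semisimple, with connected centraliser $H$. For $x\in\mathcal B(H)$ and nilpotent $e\in\mathsf h_x$, put
\[
\tau_x(e)=\tr\bigl(\pi(\gamma\exp e)\mid\pi^{G_{x,0+}}\bigr).
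\]
Then, for every nilpotent orbit $\OO\subseteq\h$,
\[
c_\OO(\pi,\gamma)=\sum_{\OO'}\bigl((P^H)^{-1}\bigr)_{\OO,\OO'}\,a_{\OO'}(\tau).
\]
\end{thm}

\begin{proof}
Lemma \ref{lem:descent}(3) says that $\rho\bigl(\sum_\OO c_\OO(\pi,\gamma)\hat\mu_\OO\bigr)=\tau$. Apply \eqref{eq:solve}.
\end{proof}

By the topological Jordan decomposition, these expansions cover all regular semisimple elements that are compact modulo the centre. Casselman's theorem \cite{Ca} reduces the other elements to this case for a Jacquet module, which again has depth $0$.

We turn to positive depth, using the notation of \cite[\S10.2]{Sp2} with $r_{-1}=0$ and $\Gamma^{-1}=0$. Thus $\pi$ is the supercuspidal representation attached to a Yu datum with twisted Levi sequence $G^0\subseteq\dots\subseteq G^\ell=G$ and characters $\phi_0,\dots,\phi_\ell$. Write $\sigma$ for the depth-$0$ supercuspidal representation of $G^0$ determined by the datum, and put $\phi=\prod_j\phi_j|_{G^0}$. Let $\Gamma$ be the sum of the generic elements that represent $\phi_0,\dots,\phi_{\ell-1}$. A subscript or superscript $g$ denotes conjugation by $g^{-1}$. We write $H^0_g$ for the connected centraliser of $\gamma$ in $G^0_g$. As in \cite{Sp2}, $\Phi_\pi$ and $\widehat O$ are the normalised character and the normalised Fourier transform of an orbital integral, and $\widetilde{\mathfrak G}$ is the twisted Gauss sum.

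\begin{cor}\label{cor:yu}
Let $\gamma$ be absolutely semisimple, with connected centraliser $H$. Assume the standing hypotheses of \cite[\S10.2]{Sp2}, including that the generic elements represent the $\phi_j\circ\exp$ on topologically nilpotent elements. Then, for $Y\in\h_{0+}\cap\h^{\mathrm{rss}}$,
\begin{multline*}
\phi_\ell(\exp Y)^{-1}\Phi_\pi(\gamma\exp Y)\\
=\sum_{\substack{g\in G^0\backslash G/H\\ \Gamma_g\in\h}}\ \sum_{\OO}
\frac{\widetilde{\mathfrak G}_{G/H}(\Gamma_g+\OO,\gamma)}{\widetilde{\mathfrak G}_{G^0_g/H^0_g}(\Gamma_g+\OO,\gamma)}\,
\phi^g(\gamma)\,c_\OO(\sigma^g,\gamma)\,\widehat O^H_{\Gamma_g+\OO}(Y).
\end{multline*}
Here $\OO$ runs over the nilpotent orbits of $H^0_g$, and $c_\OO(\sigma^g,\gamma)$ is given by Theorem \ref{thm:char}.
\end{cor}

\begin{proof}
The representation called $\pi_0$ in \cite{Sp2} is $\sigma\otimes\phi$. Since $\Gamma_g$ is central in $\h^0_g$, multiplication by $\Lambda\langle\Gamma_g,\cdot\rangle$ carries $\hat\mu_\OO$ to $\hat\mu_{\Gamma_g+\OO}$. So Fact \ref{f:exp}(2) gives
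\[
\phi_\ell^g(\exp Y)^{-1}\Phi_{\pi_0^g}(\gamma\exp Y)=\sum_\OO\phi^g(\gamma)\,c_\OO(\sigma^g,\gamma)\,\widehat O^{H^0_g}_{\Gamma_g+\OO}(Y)
\]
for topologically nilpotent, regular semisimple $Y\in\h^0_g$. The theorem of \cite[\S10.2]{Sp2} converts such expansions into one for $\pi$. It multiplies each coefficient by the displayed ratio of Gauss sums, replaces $\widehat O^{H^0_g}$ by $\widehat O^H$, and sums over $g$.
\end{proof}

\subsection{Unramified elements}

Call $X\in\g^{\mathrm{rss}}$ \emph{unramified} if all its root values have integer valuation. This holds whenever its centraliser splits over an unramified extension. Suppose that $G$ is not a torus. By \cite[Proposition 5.4]{AR}, we can write such an element as
\[
X=X_0+\varpi^n(Z+Y).
\]
Here $X_0$ is central, $n$ is an integer, $Z$ is good with centraliser $H\ne G$, and $Y\in\h_{0+}$ is unramified. Fact \ref{f:HC} removes $X_0$ and $\varpi^n$. On a torus, the only germ and the only $\hat\mu_\OO$ both equal $1$. So the following theorem expresses every $\hat\mu_\OO(X)$ and every $\Gamma_\OO(X)$ through a finite product of matrices.

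\begin{thm}\label{thm:values}
Let $Z$ be good with centraliser $H$, and let $Y\in\h_{0+}\cap\h^{\mathrm{rss}}$.
\begin{enumerate}
\item For a nilpotent orbit $\OO\subseteq\g$, define $\tau\in\cC(H)$ by $\tau_x(e)=\widehat{(m_\OO)_x}(Z+e)$. Then
\[
\hat\mu_\OO(Z+Y)=\sum_{\OO'\subseteq\h}\bigl((P^H)^{-1}a(\tau)\bigr)_{\OO'}\,\hat\mu_{\OO'}(Y).
\]
\item There is a unique $G$-equivariant family of functions $\iota_x$ on $\mathsf g_x$ such that
\[
\iota_x(Z+e)=\sum_{\OO'\subseteq\h}\Gamma_{\OO'}(Y)\,(m_{\OO'})_x(e)
\]
for $x\in\mathcal B(H)$ and nilpotent $e\in\mathsf h_x$, and that vanishes at all pairs not $G$-conjugate to such a pair $(x,Z+e)$. If $\tau_x=\hat\iota_x|_{\mathsf N_x}$, then
\[
\Gamma_\OO(Z+Y)=\bigl((P^G)^{-1}a(\tau)\bigr)_\OO.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Lemma \ref{lem:descent}(1) and \eqref{eq:solve}.

For (2), we show that $\iota_x=(I_{Z+Y})_x$ has the stated properties. If $Z+Y\in\g_{x,0}$, then $x\in\mathcal B(H)$ by \cite[Lemma 2.3.3]{KM}, and $Y$ has nilpotent image in $\mathsf h_x$. This gives the vanishing.

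An element of $G$ that conjugates $Z+Y$ into $Z+\h_{0+}$ lies in $H$, since $p$ is large \cite[\S2]{KM}. With the bijection in the proof of Lemma \ref{lem:descent}(1), this gives
\begin{multline*}
\{g\in G:\Ad(g)(Z+Y)\in Z+e+\g_{x,0+}\}\\
=G_{x,0+}\cdot\{h\in H:\Ad(h)Y\in e+\h_{x,0+}\}.
\end{multline*}
Take volumes modulo the centraliser of $Z+Y$, and use $|D_G(Z+Y)|=|D_H(Y)|$. We find that $(I_{Z+Y})_x(Z+e)=(I_Y)_x(e)$, where $I_Y$ is taken on $\h$. Fact \ref{f:hom} for $H$, with $r=0+$, gives the stated values.

Finally, Fact \ref{f:hom} for $G$, with $r=0$, shows that $\hat I_{Z+Y}=\sum_\OO\Gamma_\OO(Z+Y)\hat\mu_\OO$ on $\g_{0+}$. Since $\rho(\hat I_{Z+Y})=\tau$, the result follows from \eqref{eq:solve}.
\end{proof}

\end{document}
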